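\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\def\<{\langle}
\def\>{\rangle}
\def\d{{\rm d}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\C{\mathcal{C}}
\def\bW{\mathbf{W}}
\def\bB{\mathbf{B}}
\def\WW{\mathbb{W}}
\def\eps{\varepsilon}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Transport noise from ideal dynamics: the weak turbulence limit of reduced magnetohydrodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the ideal, unforced reduced MHD equations, started from two random trains of Alfv\'en waves of amplitude $\eps$, on the kinetic time scale $\eps^{-2}$. The solutions converge to a pair of stochastic transport equations in which the solution of each one provides the noise of the other. The convergence holds on the whole domain of existence of the limit, with an explicit rate for Gaussian data. When one train is weak, arbitrarily long kinetic times are reached, and we deduce that small-scale waves act on a weak large-scale flow as an explicit eddy viscosity. The proof writes the equations as a wave map into the group of area preserving diffeomorphisms and solves it by controlled paths in two parameters.
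\end{abstract}

\textbf{Keywords:} Transport noise, wave turbulence, reduced MHD, eddy viscosity, convergence rate, rough paths

\textbf{MSC (2020):} 60H15, 60L50, 76W05, 76F55

\section{Introduction}

This paper deals with the origin of transport noise in fluid equations. A term $\circ\,\d W\cdot\nabla$ is commonly added to such equations to represent turbulent fluctuations. When $W$ is concentrated on high Fourier modes it produces an \textit{eddy viscosity} \cite{Gal, FlaLuo}. Flandoli, Galeati and Luo \cite{FGL} made this effect quantitative and applied it to blow-up, mixing and dissipation. In these results the noise is postulated: it is white in time, its covariance is given, and the fluid does not act back on it. The derivations in \cite{FP, DP} start from small scales which are strongly damped and driven by an external random force, while \cite{CGH} assumes that the flow map has a fast chaotic component. Our aim is to obtain both the noise and the eddy viscosity from an inviscid, unforced, deterministic fluid equation, in which only the initial datum is random.

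We do so for the reduced MHD equations in the regime of \textit{weak Alfv\'en turbulence}. We identify their limit on the kinetic time scale as a system of two SPDEs with transport noise, where each noise is generated by the solution itself (Section \ref{subsec-limit}). When one family of waves dominates, the prescribed noise of \cite{FGL} is recovered, and we compute the resulting eddy viscosity (Section \ref{subsec-eddy}). Both results carry over to the three-dimensional ideal MHD equations with a sufficiently strong mean field (Section \ref{subsec-mhd}).

We use the following notation. The torus is $\T^2=\R^2/\Z^2$, $e_k(x)=e^{2\pi ik\cdot x}$, $\<f,g\>=\int_{\T^2}f\cdot g\,\d x$, and $\Pi$ is the Leray projection. We write $a\lesssim b$ if $a\le Cb$ for some constant $C$. An exponent $\alpha\in(1/3,1/2)$ is fixed throughout. For a path $f$ we set $f_{st}=f_t-f_s$, and $[f]_\alpha=\sup|f_{st}|/|t-s|^\alpha$. For $\alpha$-H\"older rough paths $\bW=(W,\WW)$ on a compact interval $I$ (see \cite{FH}), we put
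\[
\|\bW\|_I=\max\big\{[W]_\alpha,[\WW]_{2\alpha}^{1/2}\big\},\qquad
d_I(\bW,\tilde\bW)=[W-\tilde W]_\alpha+[\WW-\tilde\WW]_{2\alpha}.
\]
Smooth paths carry their canonical lift, and $\bB$ denotes the Stratonovich lift of a two-sided standard Brownian motion $B$ in $\R^m$.

\subsection{The weak turbulence limit}\label{subsec-limit}

The ideal reduced MHD equations \cite{Strauss, SNY} describe a plasma in a strong magnetic field, directed along the variable $\zeta\in\R$. The unknowns are the Els\"asser fields $z^\pm(t,\zeta,x)\in\R^2$, $x\in\T^2$, namely the sum and the difference of the transverse velocity and magnetic field. They solve
\begin{equation}\label{rmhd}
\partial_t z^\pm\mp\partial_\zeta z^\pm+z^\mp\cdot\nabla z^\pm+\nabla p=0,\qquad \dive z^\pm=0,
\end{equation}
where $\nabla$ and $\dive$ act on $x$ only. In the coordinates $u=(\zeta+t)/2$, $v=(\zeta-t)/2$ this reads
\begin{equation}\label{rmhd-null}
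\partial_v z^+=\Pi(z^-\cdot\nabla z^+),\qquad \partial_u z^-=-\Pi(z^+\cdot\nabla z^-).
\end{equation}
Time is $t=u-v$, so initial data are given on the diagonal. The data over an interval $I$ determine a classical solution uniquely on the triangle $\Delta_I=\{(u,v)\in I^2:v\le u\}$, by the usual energy argument.

Fix smooth divergence free fields $\sigma_1^\pm,\dots,\sigma_m^\pm$ on $\T^2$. For a smooth path $W$ in $\R^m$ we consider the data
\begin{equation}\label{data}
z^\pm(r,r)=\sum_j\sigma_j^\pm\,\dot W^j_r,\qquad r\in\R.
\end{equation}
We are interested in the random paths $W=W^\delta$ defined by
\begin{equation}\label{train}
\dot W^\delta_r=\delta^{-1/2}\sum_{n\in\Z}\xi_n\,\chi(r/\delta-n).
\end{equation}
Here $0\le\chi\in C_c^\infty(0,1)$ has integral one, and the $\xi_n$ are i.i.d.\ centered vectors with identity covariance and finite moments of all orders. The two trains are independent if, for instance, the components of $\xi_n$ are independent and for each $j$ one of $\sigma_j^+,\sigma_j^-$ vanishes.

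Equation \eqref{rmhd} is invariant under $z\mapsto\delta z(\delta t,\delta\zeta)$. After this change of scale, the data are trains of packets of fixed length and amplitude $\eps=\sqrt\delta$, and $t\sim1$ becomes the \textit{kinetic time} $\eps^{-2}$. Standard energy estimates control the solution only for $t\lesssim\sqrt\delta$. The global existence theorems for Alfv\'en waves \cite{BSS, CaiLei, HXY} require smallness of norms that dominate $\int\|\nabla z^\pm\|_{L^\infty}\d\zeta$, which here is of order $\delta^{-1/2}$ per unit length.

The solution will have the form
\begin{equation}\label{profiles}
z^+(u,v)=\sum_jU_j^+(u,v)\,\dot W_u^j,\qquad z^-(u,v)=\sum_jU_j^-(u,v)\,\dot W^j_v,
\end{equation}
where the \textit{profile} $U_j^\pm(u,v)$ is the vector field into which $\sigma_j^\pm$ has been deformed. The limit system for the profiles is
\begin{equation}\label{limit}
\begin{aligned}
U_i^+(u,v)&=\sigma_i^+-\sum_j\int_v^u\Pi\big(U_j^-\cdot\nabla U_i^+\big)(u,r)\circ\d B^j_r,\\
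U_i^-(u,v)&=\sigma_i^--\sum_j\int_v^u\Pi\big(U_j^+\cdot\nabla U_i^-\big)(r,v)\circ\d B^j_r.
\end{aligned}
\end{equation}
For fixed $u$, the first line is a linear equation with the transport noise $\sum_jU_j^-\circ\d B^j$. For fixed $v$, the second line has the noise $\sum_jU_j^+\circ\d B^j$. Solutions over an interval $I$ are defined pathwise, in Lagrangian variables, in Section \ref{subsec-lagr}. The maximal domain of existence is the random set
\[
\mathcal D=\{(u,v):v<u,\ \text{there is a solution over }[v,u]\}.
\]

\begin{theorem}\label{thm-limit}
The following statements hold almost surely.
\begin{itemize}
\item[\rm(i)] Over any interval $I$ there is at most one solution, and it restricts to a solution over each subinterval. Its profiles belong to $C(\Delta_I;C^5(\T^2))$, are divergence free and have constant $L^2$-norm. They satisfy \eqref{limit} against smooth test fields, the integrals being rough integrals with respect to $\bB$.
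\item[\rm(ii)] $\mathcal D$ contains all points with $v<u$ in a neighborhood of the diagonal.
\item[\rm(iii)] If the fields $\sigma_j^+$ are replaced by $\lambda\sigma_j^+$, then any given point with $v<u$ belongs to $\mathcal D$ for all sufficiently small $|\lambda|$.
\end{itemize}
Moreover $\P((u,v)\notin\mathcal D)\le Ce^{-c/(u-v)}$, with $C,c>0$ depending only on $\alpha$ and $\sigma^\pm$.
\end{theorem}

Our main result says that \eqref{limit} describes the deterministic dynamics on all of $\mathcal D$.

\begin{theorem}\label{thm-main}
Given any sequence $\delta\to0$, the paths $W^\delta$ and $B$ can be realized on one probability space so that the following holds almost surely. Let $I$ be any interval over which the limit system has a solution $U$. Then, for $\delta$ small enough, \eqref{rmhd} with data \eqref{data}--\eqref{train} has a classical solution $z^{\delta}$ on $\Delta_I$. It has the form \eqref{profiles}, with profiles satisfying
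\begin{equation}\label{conv}
\max_{j,\pm}\,\sup_{\Delta_I}\big\|U_j^{\pm,\delta}-U_j^\pm\big\|_{C^5}\longrightarrow0 .
\end{equation}
For every smooth field $\psi$, uniformly on $\Delta_I$,
\begin{equation}\label{conv-noise}
\int_v^u\<z^{-,\delta}(u,r),\psi\>\,\d r\longrightarrow\sum_j\int_v^u\<U_j^-(u,r),\psi\>\circ\d B^j_r,
\end{equation}
and symmetrically for $z^{+,\delta}$. If $1/\delta$ runs over the positive integers and $\xi_n=\delta^{-1/2}(B_{(n+1)\delta}-B_{n\delta})$, then the left-hand side of \eqref{conv} is $O(\delta^\gamma)$ for every $\gamma<1/2-\alpha$.
\end{theorem}

\begin{remark}
\begin{itemize}
\item[\rm(1)] No smallness of the kinetic time is assumed. In this respect the result is analogous to that of Deng and Hani \cite{DH}, who derived the wave kinetic equation from the cubic Schr\"odinger equation for as long as the kinetic solution exists. Equation \eqref{rmhd} is quasilinear and not dispersive. For another quasilinear fluid model, gravity water waves, long time existence with random data is proved in \cite{DIP} on intervals shorter than the kinetic time.

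\item[\rm(2)] In the physical literature this regime is described by a closed kinetic equation for the energy spectrum \cite{GNNP, LG}. The role of the modes independent of $\zeta$ is debated \cite{SNY}, and simulations show intermittency \cite{MKG}. The picture of one wave as a short-correlated random coefficient for the other is present in \cite{LG}. System \eqref{limit} makes it exact, with no closure assumption.

On a fixed torus the limit spectrum is random. Indeed, let $\psi$ be divergence free and orthogonal to all the $\sigma_i^+$. By \eqref{limit}, as $t=u-v\to0$, the normalized energy $t^{-1}\sum_i\<U_i^+,\psi\>^2$ converges in law to $\sum_i\big(\sum_j\<\sigma_i^+,\sigma_j^-\cdot\nabla\psi\>B_1^j\big)^2$.

\item[\rm(3)] We do not treat the limit of a large transverse box, and we do not know whether \eqref{limit} can blow up when both trains are strong.
\end{itemize}
\end{remark}

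\subsection{Eddy viscosity}\label{subsec-eddy}

Let $\kappa>0$, and let $\theta_k$ be constant for $N\le|k|\le2N$ and zero otherwise, with $\sum_{k\in\Z^2}\theta_k^2=1$. Let $a_k=a_{-k}$ be a unit vector orthogonal to $k$. Choosing one $k$ from each pair $\pm k$ in the shell, we denote by $\sigma_1,\dots,\sigma_m$ the fields
\[
\sqrt{8\kappa}\,\theta_ka_k\cos(2\pi k\cdot x),\qquad \sqrt{8\kappa}\,\theta_ka_k\sin(2\pi k\cdot x).
\]
Then $\sum_j\sigma_jB^j$ is the noise used in \cite{FGL}. The wave train
\[
w^+=0,\qquad w^-=\sum_j\sigma_j\dot W_v^{\delta,j}
\]
is an exact solution of \eqref{rmhd}. We add to its initial velocity a large-scale flow $\lambda\varphi(x)$, with $\varphi$ smooth and divergence free. In other words, we solve \eqref{rmhd} with
\begin{equation}\label{data-eddy}
z^\pm|_{t=0}=w^\pm|_{t=0}+\lambda\varphi .
\end{equation}

\begin{theorem}\label{thm-eddy}
Fix $t>0$ and a divergence free trigonometric polynomial $\psi$, and couple $W^\delta$ with $B$ as in Theorem \ref{thm-main}. For every $N$, almost surely, the solution of \eqref{rmhd}, \eqref{data-eddy} is classical on a triangle containing $\{t\}\times\{0\le\zeta\le1\}$ whenever $|\lambda|+\delta$ is small enough, and the joint limits
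\[
\ell_N^\pm=\lim_{\lambda,\delta\to0}\frac1\lambda\int_0^1\big\<(z^\pm-w^\pm)(t,\zeta),\psi\big\>\,\d\zeta
\]
exist. With a constant depending only on $\kappa,t,\psi$, they satisfy
\[
\E\Big[\big|\ell_N^\pm-\<e^{\kappa t\Delta/4}\varphi,\psi\>\big|^2\Big]^{1/2}\lesssim \frac{\|\varphi\|_{L^2}}N .
\]
\end{theorem}

The two signs have the same limit as $N\to\infty$. Thus the large-scale velocity follows the Stokes equation with viscosity $\kappa/4$, and no large-scale magnetic field is created. This is a statement of linear response: we do not obtain the nonlinear Navier--Stokes equations. The admissible size of $\lambda$ does not depend on $\delta$. The factor $1/4$ is the one found by Luo \cite{Luo} for a prescribed noise acting on a 2D velocity field.

\subsection{The three-dimensional MHD equations}\label{subsec-mhd}

The ideal incompressible MHD equations on $\T^2\times\R$, with a mean field of strength $L$ along $x_3$, are
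\begin{equation}\label{mhd}
\partial_t y^\pm\mp L\partial_3y^\pm+y^\mp\cdot\nabla y^\pm+\nabla q=0,\qquad\dive y^\pm=0,
\end{equation}
where now $\nabla$ is three-dimensional. We record the elementary link with \eqref{rmhd}.

\begin{proposition}\label{prop-mhd}
Let $z^\pm$ be a $C^6$ solution of \eqref{rmhd} for $t\in[0,T]$, compactly supported in $\zeta$, and set $\bar y^\pm=(z^\pm(t,x_3/L,x),0)$. For $L$ large, the solution of \eqref{mhd} with data $\bar y^\pm|_{t=0}$ exists on $[0,T]$, and $\sup_{t\le T}\|y^\pm-\bar y^\pm\|_{H^3}\lesssim L^{-1/2}$, with a constant depending on $z$.
\end{proposition}

In Theorem \ref{thm-main}, take for instance $I=[0,T]$ and $\delta=T/n$, and remove the packets outside $I$. The solution on $\Delta_I$ is unchanged. It extends to all $t\ge0$, since the two trains do not overlap outside $\Delta_I$. Hence \eqref{limit} is also a limit of solutions of \eqref{mhd}, provided $L\to\infty$ fast enough as $\delta\to0$. The same is true for Theorem \ref{thm-eddy}, whose proof is unaffected by a smooth cut-off of the data outside the relevant interval.

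\subsection{Our strategy}

Iterating \eqref{rmhd-null} costs one derivative at each step, and the two equations evolve in different variables, so that each noise depends on the field it transports. We deal with these difficulties in three steps.

\begin{itemize}
\item The operators $\partial_u+z^+\cdot\nabla$ and $\partial_v-z^-\cdot\nabla$ commute. Hence there is one flow $X$ with $\partial_uX=z^+\circ X$ and $\partial_vX=-z^-\circ X$. It solves the wave map equation $\partial_u\partial_vX=(\nabla p)\circ X$. By the observation of Ebin and Marsden \cite{EM}, the right-hand side loses no derivative.
\item We take $X$ and the composed profiles $U_j^\pm\circ X$ as unknowns. They solve a first order hyperbolic system in a Hilbert space, with analytic coefficients, driven by $\d W_u$ and $\d W_v$.
\item This system is solved by contraction on small cells, in a space of controlled paths with values in controlled paths. The same contraction, run over a two-dimensional algebra of scalars, gives Lipschitz dependence on the rough path, which then propagates from cell to cell.
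\end{itemize}

Wave maps with Brownian data and compact finite-dimensional targets were solved locally by Bringmann, L\"uhrmann and Staffilani \cite{BLS} with paracontrolled methods, see also \cite{BJ}. The form \eqref{profiles} is close in spirit to their modulated waves. Controlled paths are due to Gubinelli \cite{Gub}, and two-parameter versions appear in \cite{CG, GH}. The last step in the proof of Theorem \ref{thm-eddy} is the martingale estimate of \cite{Gal, FGL}.

Section \ref{sec-prelim} contains the analytic tools. Theorems \ref{thm-limit} and \ref{thm-main} are proved in Section \ref{sec-main}, while Theorem \ref{thm-eddy} and Proposition \ref{prop-mhd} are proved in Section \ref{sec-eddy}.

\section{Preliminaries}\label{sec-prelim}

We first study the pressure in Lagrangian variables, then collect some estimates on controlled paths, and finally solve an abstract rough hyperbolic system. A map between Banach spaces is called analytic if, near each point $z$, it is the sum of a series $\sum_nL_n(\cdot-z,\dots,\cdot-z)$, with $L_n$ an $n$-linear map and $\|L_n\|\le AR^{-n}$. By re-expanding the series, $A$ and $R$ can be chosen uniformly for $z$ in a compact set.

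\subsection{The pressure in Lagrangian variables}

Let $H=H^8(\T^2;\R^2)\subset C^6$ and $\mathcal O=\{X\in{\rm id}+H:\det\nabla X>0\}$, which we identify with an open subset of $H$. Each $X\in\mathcal O$ is a covering of $\T^2$ homotopic to the identity, hence a diffeomorphism. For $V,\tilde V\in H$ define
\begin{equation}\label{Gamma}
\Gamma(X)(V,\tilde V)=(\nabla p)\circ X,\qquad-\Delta p=\varrho-\int_{\T^2}\varrho,
\end{equation}
where $\varrho=\tr\big(\nabla(V\circ X^{-1})\,\nabla(\tilde V\circ X^{-1})\big)$. The next lemma is a version of the theorem of Ebin and Marsden \cite{EM}.

\begin{lemma}\label{lem-Gamma}
$\Gamma$ is an analytic map from $\mathcal O$ to the space of bounded symmetric bilinear maps $H\times H\to H$.
\end{lemma}

\begin{proof}
Let $J=\det\nabla X$ and $F=(\nabla X)^{-1}$, and let $F_l$ be the $l$-th column of $F$. Since $H^7$ is an algebra, $J$ and $F$ are analytic functions of $X$ with values in $H^7$. The same is true of the bilinear map $(V,\tilde V)\mapsto\varrho\circ X=\tr(\nabla V\,F\,\nabla\tilde V\,F)$.

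The function $\partial_lp$ has zero mean and solves $-\Delta\partial_lp=\partial_l\varrho$. Changing variables, the $l$-th component of $\Gamma$ is characterized by
\[
-\dive\big(JFF^{\top}\nabla\Gamma_l\big)=\dive\big(J\,(\varrho\circ X)\,F_l\big),\qquad\int_{\T^2}J\,\Gamma_l=0 .
\]
The right-hand side lies in the space $H_0^6$ of mean zero $H^6$ functions. By the Lax--Milgram lemma and elliptic regularity with $H^7$ coefficients, $f\mapsto\big(\dive(JFF^\top\nabla f),\int Jf\big)$ is an isomorphism from $H^8$ onto $H^6_0\times\R$. It depends analytically on $X$, and by the Neumann series so does its inverse.
\end{proof}

\subsection{Controlled paths in two parameters}\label{subsec-controlled}

It is convenient to let the components of the rough path take values in a commutative Banach algebra $\Lambda$. The basic case is $\Lambda=\R$, and the only other one is described at the end of this subsection. We thus assume
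\[
\WW^{ij}_{st}=\WW^{ij}_{sr}+\WW^{ij}_{rt}+W^i_{sr}W^j_{rt},\qquad[W]_\alpha\le M,\quad[\WW]_{2\alpha}\le M .
\]
All Banach spaces below are Banach $\Lambda$-modules, multilinear means $\Lambda$-multilinear, and finite products carry the maximum norm.

Let $E$ be such a space and let $I$ be an interval of length $h$. We denote by $\C_I(E)$ the Banach space of pairs $(f,f'):I\to E\times E^m$ for which
\[
\|f\|_I=\max\big\{\|f\|_\infty,\ h^\alpha\|f'\|_\infty,\ h^{2\alpha}[f']_\alpha,\ h^{2\alpha}[R^f]_{2\alpha}\big\}<\infty ,
\]
where $R^f_{st}=f_{st}-f'_sW_{st}$. We call $f'$ the derivative of $f$; constants have derivative zero. Note that
\begin{equation}\label{holder}
|f_{st}|\le(M+1)\,\|f\|_I\,(|t-s|/h)^\alpha .
\end{equation}

\begin{lemma}\label{lem-controlled}
There is a constant $C$, depending only on $M,m,\alpha$, with the following properties.
\begin{itemize}
\item[\rm(a)] A bounded $n$-linear map $L:E^n\to\tilde E$ induces, by the Leibniz rule, an $n$-linear map $\C_I(E)^n\to\C_I(\tilde E)$ of norm at most $C^{n-1}\|L\|$.
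\item[\rm(b)] For $s_0\in I$, the rough integral $f\mapsto\int_{s_0}^\cdot f\,\d W^j$ is an operator on $\C_I(E)$ of norm at most $Ch^\alpha$. The derivative of the integral is $f$ in the $j$-th component and zero in the others.
\item[\rm(c)] The diagonal trace $f\mapsto(r\mapsto f_r(r))$, with derivative $f'_r(r)+(f_r)'(r)$, maps $\C_I(\C_I(E))$ to $\C_I(E)$ with norm at most $C$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The linear case is clear. The bilinear case, also for two different spaces, follows from \eqref{holder} and
\[
R^{L(f,g)}_{st}=L(R^f_{st},g_s)+L(f_s,R^g_{st})+L(f_{st},g_{st}).
\]
In general we insert the arguments one at a time, each insertion being a bilinear evaluation map of norm at most one.

(b) Set $\Xi_{st}=f_sW^j_{st}+f'_s\WW^{\cdot j}_{st}$. Then
\[
\Xi_{st}-\Xi_{sr}-\Xi_{rt}=-R^f_{sr}W^j_{rt}-f'_{sr}\WW^{\cdot j}_{rt}.
\]
Since $3\alpha>1$, the sewing lemma \cite[Lemma 4.2]{FH} gives
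\[
\Big|\int_s^tf\,\d W^j-\Xi_{st}\Big|\lesssim h^{-2\alpha}\|f\|_I|t-s|^{3\alpha}.
\]
Hence the remainder of the integral is at most $Ch^{-\alpha}\|f\|_I|t-s|^{2\alpha}$. This and \eqref{holder} bound all four terms of the norm.

(c) The remainder of the trace is
\[
R^f_{st}(t)+\big(f'_s(t)-f'_s(s)\big)W_{st}+R^{f_s}_{st}.
\]
Each term is at most $C\|f\|(|t-s|/h)^{2\alpha}$; for the second one, apply \eqref{holder} to $f'_s$, whose norm is at most $h^{-\alpha}\|f\|$. The increments of the derivative are estimated in the same way, changing one variable at a time.
\end{proof}

For a rectangle $Q=I\times I'$ we set $\C_Q(E)=\C_I(\C_{I'}(E))$, with norm $\|\cdot\|_Q$. Its elements are functions of $(u,v)\in Q$, together with their derivatives. Lemma \ref{lem-controlled} has the following consequences.
\begin{itemize}
\item $n$-linear maps act on $\C_Q$ with norm at most $C^{2n}\|L\|$.
\item Traces on horizontal and vertical lines are bounded, and so are the embeddings of functions of one variable.
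\item If the sides of $Q$ have length at most $h$, integration in either variable has norm $\lesssim h^\alpha$.
\item If $I=I'$, the last bound also holds for integration starting from the diagonal, which is defined by subtracting the diagonal trace.
\end{itemize}
Moreover, if $f\in\C_{Q_0}(E)$ is fixed, $Q\subset Q_0$ has sides at most $h$, and $z$ is a value of $f$ on $Q$, then
\begin{equation}\label{restrict}
\|f-z\|_Q\lesssim h^\alpha .
\end{equation}
Indeed $f$ is H\"older continuous, and every term of the norm other than the supremum carries at least a factor $h^\alpha$.

We now explain how to compare two real rough paths $\bW,\tilde\bW$. Each of the above norms has the form $\sup_q|q(f)|$, where $q$ runs over weighted values, increments and remainders. For $f$ controlled by $\bW$ and $\tilde f$ controlled by $\tilde\bW$, we put $\dist(f,\tilde f)=\sup_q|q(f)-q(\tilde f)|$, each remainder being computed with its own path. Given $\eta>0$, we equip $\Lambda=\R\times\R$ and $E\times E$ with the norm
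\begin{equation}\label{pair}
|(x,\tilde x)|=\max\{|x|,|\tilde x|\}+\eta^{-1}|x-\tilde x|
\end{equation}
and with componentwise operations. Then $\Lambda$ is a Banach algebra, and multilinear maps act on pairs with no increase of norm. If $\eta\ge d_I(\bW,\tilde\bW)$, the pair $(\bW,\tilde\bW)$ is a $\Lambda$-valued rough path with bound $M+1$. The paths it controls are the pairs $(f,\tilde f)$, and
\begin{equation}\label{pair-norm}
\max\big\{\|f\|,\|\tilde f\|,\eta^{-1}\dist(f,\tilde f)\big\}\le\|(f,\tilde f)\|\le\max\{\|f\|,\|\tilde f\|\}+\eta^{-1}\dist(f,\tilde f).
\end{equation}

\subsection{A rough hyperbolic system}

Let $E=E_+\times E_-$ be a real Banach space, $O\subset E$ an open set, and $G_j=(G_j^+,G_j^-):O\to E$ analytic maps. Given a real rough path $\bW$ on $I$ and $Z_0\in\C_I(E)$ with values in $O$, we consider
\begin{equation}\label{abstract}
\d_vZ^+=\sum_jG_j^+(Z)\,\d W_v^j,\qquad\d_uZ^-=\sum_jG_j^-(Z)\,\d W_u^j,\qquad Z(r,r)=Z_0(r).
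\end{equation}
A partition of $I$ into consecutive closed intervals $I_1,\dots,I_n$ defines the \textit{cells} $Q_{kl}=I_k\times I_l$, $l\le k$, which cover $\Delta_I$. On a cell, the integral form of \eqref{abstract} is
\begin{equation}\label{cell}
\begin{aligned}
Z^+(u,v)&=f^+(u)+\sum_j\int_{v_*}^vG_j^+(Z(u,r))\,\d W^j_r,\\
Z^-(u,v)&=f^-(v)+\sum_j\int_{u_*}^uG_j^-(Z(r,v))\,\d W^j_r .
\end{aligned}
\end{equation}
Here $v_*=u$ and $u_*=v$ if $k=l$, while $v_*=\max I_l$ and $u_*=\min I_k$ if $l<k$. We call $f=(f^+(u),f^-(v))\in\C_Q(E)$ the \textit{incoming data}.

\begin{definition}\label{def-sol}
A solution of \eqref{abstract} over $I$ consists of a partition and, on each cell $Q$, an $O$-valued element $Z\in\C_Q(E)$ satisfying \eqref{cell} in $\C_Q(E)$. The integrands $G_j(Z)$, with derivatives given by the chain rule, are required to belong to $\C_Q(E)$. On $Q_{kk}$ the incoming data are $f^\pm=Z_0^\pm$. On $Q_{kl}$ with $l<k$, $f^+$ is the trace of $Z^+$ from $Q_{k,l+1}$ and $f^-$ is the trace of $Z^-$ from $Q_{k-1,l}$.
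\end{definition}

By additivity of the integral, a solution restricts to a solution for any finer partition, and we identify the two.

\begin{lemma}\label{lem-cell}
Let $K\subset O$ be compact and $M\ge1$. There are $\rho,h_0,C>0$ such that the following holds for every $z\in K$, every cell $Q$ with sides at most $h_0$, and all rough paths with bound $M$. If $\|f-z\|_Q\le\rho$, then \eqref{cell} has exactly one solution with $\|Z-z\|_Q\le2\rho$. If $(\bW,f)$ and $(\tilde\bW,\tilde f)$ satisfy $\|f-z\|_Q,\|\tilde f-z\|_Q\le\rho/2$, then
\[
\dist(Z,\tilde Z)\le C\big(d_I(\bW,\tilde\bW)+\dist(f,\tilde f)\big).
\]
\end{lemma}

\begin{proof}
We prove the first assertion for an arbitrary algebra $\Lambda$ and with the bound $M+1$. Let $A,R$ be the constants in the expansions of the $G_j$ at the points of $K$. Let $C_1\ge1$ be such that $n$-linear maps act on $\C_Q$ with norm at most $C_1^n\|L\|$, and the integral operator in \eqref{cell} has norm at most $C_1h_0^\alpha$. Set $\rho=R/(8C_1)$.

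On the ball $\|Z-z\|_Q\le2\rho$, the series for $G_j(Z)$ converges in $\C_Q(E)$. Its sum is bounded by $A\sum_n4^{-n}\le2A$, and it has Lipschitz constant at most $A(2\rho)^{-1}\sum_nn4^{-n}\le A/\rho$. If $2AC_1h_0^\alpha\le\rho$, the right-hand side of \eqref{cell} maps the ball into itself and is a contraction.

For the second assertion we apply the first one to pairs, with the norm \eqref{pair} and any
\[
\eta>\max\big\{d_I(\bW,\tilde\bW),\ 2\dist(f,\tilde f)/\rho\big\}.
\]
By \eqref{pair-norm}, $\|(f,\tilde f)-(z,z)\|_Q\le\rho$. The components of the resulting fixed point are $Z$ and $\tilde Z$, by uniqueness. Using \eqref{pair-norm} again, we get $\dist(Z,\tilde Z)\le2\rho\eta$.
\end{proof}

\begin{proposition}\label{prop-stab}
System \eqref{abstract} has at most one solution over $I$. If it has a solution $Z$, there are $c,C>0$ with the following property. Whenever
\[
D:=d_I(\bW,\tilde\bW)+\dist(Z_0,\tilde Z_0)\le c,
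\]
the system for $(\tilde\bW,\tilde Z_0)$ has a solution $\tilde Z$ over $I$, and $\dist(Z,\tilde Z)\le CD$ on each cell of a fixed partition.
\end{proposition}

\begin{proof}
Let $K$ be the range of $Z$, which is compact, and let $M$ exceed the bound of $\bW$ by one. For each cell, let $z$ be the value of $Z$ at the corner $(u_*,v_*)$, or at a diagonal point if $k=l$. This value is determined by the incoming data. By \eqref{restrict}, we can refine the partition so that its mesh is at most $h_0$ and $\|Z-z\|_Q,\|f-z\|_Q\le\rho/4$ on every cell. Then $Z$ is, on each cell, the solution given by Lemma \ref{lem-cell}.

Given two solutions, we do this with a common partition and with $K$ the union of their ranges. They then agree by induction on $k-l$.

We construct $\tilde Z$ by the same induction. On diagonal cells, $\dist(f,\tilde f)\le D$. On any other cell, $\dist(f,\tilde f)$ is bounded by the distances on the two preceding cells, hence by a constant times $D$. If $c$ is small, this is at most $\rho/4$, so that Lemma \ref{lem-cell} provides $\tilde Z$ and the estimate on that cell. There are finitely many cells.
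\end{proof}

\section{Proofs of Theorems \ref{thm-limit} and \ref{thm-main}}\label{sec-main}

We first put \eqref{rmhd} in the form \eqref{abstract}, and then pass to the limit in the random data.

\subsection{The Lagrangian system}\label{subsec-lagr}

Given a rough path on $I$, consider the equation of the initial magnetic field lines,
\begin{equation}\label{Y}
\d Y=\sum_j(\sigma_j^+-\sigma_j^-)\circ Y\,\d W^j,\qquad Y_{\min I}={\rm id},
\end{equation}
where $\circ$ denotes composition. The maps $X\mapsto\sigma_j^\pm\circ X$ are smooth on ${\rm id}+H$, with derivatives bounded on bounded sets. The theory of rough differential equations \cite[Chapter 8]{FH} gives a solution in $\mathcal O$ on an interval whose length depends only on $M$ and $\sigma^\pm$. Right composition with a fixed element of $\mathcal O$ is a bounded affine map which preserves the equation. We can therefore restart from the identity, and $Y$ exists on all of $I$. By \cite[Chapters 7 and 8]{FH}, the controlled path
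\[
Z_0=\big(Y,(\sigma_j^+\circ Y)_j\,;\,(\sigma_j^-\circ Y)_j\big)
\]
depends on $\bW$ in a locally Lipschitz way for $\dist$. The same holds for its dependence on a scalar factor multiplying some of the $\sigma_j^\pm$, which can be treated as a constant component of the solution.

The \textit{Lagrangian system} is \eqref{abstract} with this datum, with $Z^+=(X,(V_i^+)_i)\in\mathcal O\times H^m$ and $Z^-=(V_i^-)_i\in H^m$, and with the equations
\begin{equation}\label{lagr}
\begin{gathered}
\d_vX=-\sum_jV_j^-\,\d W^j_v,\qquad
\d_vV_i^+=\sum_j\Gamma(X)(V_i^+,V_j^-)\,\d W_v^j,\\
\d_uV_i^-=-\sum_j\Gamma(X)(V_j^+,V_i^-)\,\d W_u^j .
\end{gathered}
\end{equation}
Its coefficients are analytic by Lemma \ref{lem-Gamma}. The profiles of a solution are $U_i^\pm=V_i^\pm\circ X^{-1}$. The map $(V,X)\mapsto V\circ X^{-1}$ is locally Lipschitz from $H\times\mathcal O$ to $C^5$.

A \textit{solution of the limit system} over $I$ is a solution of the Lagrangian system with $\bW=\bB$, in the sense of Definition \ref{def-sol}. Right composition with a fixed diffeomorphism preserves \eqref{lagr} and leaves the profiles unchanged. Hence the starting point in \eqref{Y} plays no role, and solutions restrict to subintervals.

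\begin{lemma}\label{lem-smooth}
Let $W$ be smooth and let $Z$ solve the Lagrangian system over $I$. Then the profiles are $C^6$ in $(u,v,x)$ and divergence free, $\det\nabla X=1$, and the fields \eqref{profiles} satisfy
\begin{equation}\label{eq-profiles}
\partial_vU_i^+=\Pi(z^-\cdot\nabla U_i^+),\qquad\partial_uU_i^-=-\Pi(z^+\cdot\nabla U_i^-),\qquad U_i^\pm(r,r)=\sigma_i^\pm .
\end{equation}
In particular, $z^\pm$ solve \eqref{rmhd}, \eqref{data} on $\Delta_I$.
\end{lemma}

\begin{proof}
The integrals in \eqref{cell} are now Riemann integrals. Across a vertical line of the partition, $Z^-$ is continuous by definition. The two traces of $Z^+$ on that line solve the same ODE in $v$, with the same value on the diagonal, so they coincide. Horizontal lines are treated symmetrically. Thus $Z$ is a continuous solution on $\Delta_I$ of a semilinear hyperbolic system with smooth coefficients and data. Its difference quotients in $\zeta$ solve a linear Volterra system, and the usual induction shows that $Z$ is smooth in $(u,v)$. This gives the regularity of the profiles.

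By \eqref{lagr}, $\partial_vX=-z^-\circ X$. Again by \eqref{lagr}, the quantity $\partial_uX-\sum_iV_i^+\dot W_u^i$ does not depend on $v$. It vanishes on the diagonal, where $\partial_uX+\partial_vX=\dot Y$. Therefore $\partial_uX=z^+\circ X$.

The equation for $V_i^+$ now says that $U=U_i^+$ satisfies $\partial_vU-z^-\cdot\nabla U=\nabla p$, with $p$ as in \eqref{Gamma} and $\varrho=\tr(\nabla U\nabla z^-)$. Taking the divergence,
\[
(\partial_v-z^-\cdot\nabla)\dive U=\varrho+\Delta p=\int_{\T^2}\varrho=\int_{\T^2}\dive U\,\dive z^- .
\]
Since $\dive U=0$ on the diagonal, Gronwall's lemma gives $\dive U=0$ everywhere. The same argument in the variable $u$ applies to $U_i^-$, and \eqref{eq-profiles} follows. As $z^-$ is divergence free and $Y$ preserves area, $\det\nabla X=1$. Finally, we multiply \eqref{eq-profiles} by $\dot W_u^i$, respectively by $\dot W_v^i$, and sum over $i$ to obtain \eqref{rmhd-null}. The two pressures agree by the symmetry of $\Gamma$.
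\end{proof}

We shall also use an \textit{extended system}. Given a smooth divergence free $\varphi$, it has one more component $V_*$ of $Z^+$, with
\begin{equation}\label{probe}
\d_vV_*=\sum_j\Gamma(X)(V_*,V_j^-)\,\d W_v^j,\qquad V_*(r,r)=\varphi\circ Y_r .
\end{equation}
This component does not enter the other equations. Lemma \ref{lem-smooth} applies to $U_*=V_*\circ X^{-1}$ as it does to $U_i^+$.

\begin{lemma}\label{lem-one-train}
If all the $\sigma_j^+$ vanish, then for any rough path the Lagrangian system and the extended system have a solution over every interval.
\end{lemma}

\begin{proof}
By \eqref{Y}, the functions $X(u,v)=Y_v$, $V_i^+=0$, $V_i^-(u,v)=\sigma_i^-\circ Y_v$ solve \eqref{lagr}. Consider the linear equation
\[
\d T=\sum_j\Gamma(Y)(T\,\cdot\,,\sigma_j^-\circ Y)\,\d W^j,\qquad T_{\min I}={\rm Id},
\]
for bounded operators on $H$. Its coefficients are fixed controlled paths. By Lemma \ref{lem-controlled}, on every sufficiently short interval it has a propagator which is close to the identity in the controlled norm. The Neumann series shows that this propagator has a controlled inverse. Composing the propagators we obtain $T$ on $I$, and $V_*(u,v)=T_vT_u^{-1}(\varphi\circ Y_u)$ solves \eqref{probe} on every cell.
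\end{proof}

\subsection{Passage to the limit}

\begin{proof}[Proof of Theorem \ref{thm-limit}]
(i) Uniqueness is contained in Proposition \ref{prop-stab}, and restriction was discussed above. Almost surely, $\bB$ is a limit of smooth paths for $d_I$. By Proposition \ref{prop-stab}, a solution $Z$ is then a limit, for $\dist$ on each cell, of solutions driven by smooth paths. By Lemma \ref{lem-smooth}, their profiles are continuous and divergence free, they have constant $L^2$-norm, and $\det\nabla X=1$. These properties pass to the limit.

For a smooth divergence free $\psi$, \eqref{eq-profiles} gives
\begin{equation}\label{weak}
\<U_i^+(u,v),\psi\>=\<\sigma_i^+,\psi\>+\sum_j\int_v^u\<U_i^+,U_j^-\cdot\nabla\psi\>(u,r)\,\d W_r^j .
\end{equation}
The integrand equals $\int_{\T^2}V_i^+\cdot\big((\nabla\psi)\circ X\big)V_j^-$. This is a smooth function of $Z$, with derivatives bounded on bounded sets. Composition with such functions and rough integration are continuous for $\dist$ \cite[Chapters 4 and 7]{FH}. Hence \eqref{weak} passes to the limit, which is the first line of \eqref{limit}. The second line is obtained in the same way.

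(ii) Let $z=Z_0(\min I)$, which does not depend on the path. If $\|\bW\|_I\le1$ and $I$ is short, then $\|Z_0-z\|_I\lesssim|I|^\alpha$. By Lemma \ref{lem-cell} with a single cell, there is a solution whenever $|I|\le h_1$, for a constant $h_1>0$. The system is invariant under affine changes of the parameter $r$, so there is a solution whenever
\[
|I|^\alpha\|\bW\|_I\le h_1^\alpha .
\]
This proves (ii). If $|I|=t$, then $|I|^\alpha\|\bB\|_I$ has the law of $\sqrt t\,\|\bB\|_{[0,1]}$, and $\|\bB\|_{[0,1]}$ has Gaussian tails \cite{FH}. The probability estimate follows. The event in question is measurable, because solvability is an open condition on the rough path.

(iii) This follows from Lemma \ref{lem-one-train} and Proposition \ref{prop-stab}, since $Z_0$ depends continuously on $\lambda$.
\end{proof}

\begin{lemma}\label{lem-donsker}
Given a sequence $\delta\to0$, one can couple $W^\delta$ and $B$ so that, almost surely, $d_I(\bW^\delta,\bB)\to0$ for every $I$. In the Gaussian case of Theorem \ref{thm-main}, $d_I(\bW^\delta,\bB)=O(\delta^\gamma)$ for every $\gamma<1/2-\alpha$.
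\end{lemma}

\begin{proof}
Up to a constant, $W^\delta=P^\delta\circ\tau_\delta$. Here $P^\delta$ is the piecewise linear random walk with steps $\sqrt\delta\,\xi_n$, and $\tau_\delta$ is a nondecreasing map with Lipschitz constant $\|\chi\|_\infty$ and $|\tau_\delta(r)-r|\le\delta$.

Since the steps have moments of all orders, the rough path version of Donsker's theorem \cite{BFH} states that the lift of $P^\delta$ converges in law to $\bB$ in the $\alpha'$-H\"older topology, for any $\alpha'\in(\alpha,1/2)$. The time change multiplies the $\alpha'$-H\"older bounds by at most a constant. It changes the lift by $O(\delta^{\alpha'})$ in the uniform norm, with a tight random constant. By interpolation, $\bW^\delta\to\bB$ in law for $d_I$. The space of geometric rough paths is Polish, so Skorokhod's theorem gives the coupling.

In the Gaussian case, $W^\delta$ and $B$ have the same increments between points of $\delta\Z$. Between two such points, their second levels differ by the sum of the independent, centered L\'evy areas of $B$ on the intervals of the grid. Adding the two incomplete intervals at the ends, we find
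\[
\E|W^\delta_{st}-B_{st}|^2\lesssim\delta\wedge|t-s|,\qquad\E|\WW^\delta_{st}-\mathbb B_{st}|^2\lesssim|t-s|\,(\delta\wedge|t-s|).
\]
Gaussian hypercontractivity and Kolmogorov's criterion for the rough path distance \cite[Theorem 3.3]{FH} give $\|d_I(\bW^\delta,\bB)\|_{L^q}\lesssim\delta^\gamma$ for all $q<\infty$ and $\gamma<1/2-\alpha$. We conclude by the Borel--Cantelli lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
We use the coupling of Lemma \ref{lem-donsker}. Let $Z$ be the solution of the limit system over $I$. The data satisfy $\dist(Z_0,Z_0^\delta)\lesssim d_I(\bW^\delta,\bB)$. By Proposition \ref{prop-stab}, for small $\delta$ the Lagrangian system driven by $W^\delta$ has a solution $Z^\delta$ over $I$, and on each cell
\[
\dist(Z,Z^\delta)\lesssim d_I(\bW^\delta,\bB).
\]
Lemma \ref{lem-smooth} turns $Z^\delta$ into a classical solution of \eqref{rmhd} of the form \eqref{profiles}. The local Lipschitz continuity of $(V,X)\mapsto V\circ X^{-1}$ gives \eqref{conv} and its rate. Finally, the left-hand side of \eqref{conv-noise} equals
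\[
\sum_j\int_v^u\big\<V_j^{-,\delta},\psi\circ X^\delta\big\>(u,r)\,\d W^{\delta,j}_r .
\]
It converges uniformly, by the argument used for \eqref{weak}.
\end{proof}

\section{Proofs of Theorem \ref{thm-eddy} and Proposition \ref{prop-mhd}}\label{sec-eddy}

\subsection{Proof of Theorem \ref{thm-eddy}}

\textit{Step 1: the limit $\lambda,\delta\to0$.} We add to $W^\delta$ and to $B$ the component $W^0_r=r$. The new second order terms are Young integrals, so the enlarged rough paths still converge. The data \eqref{data-eddy} have the form \eqref{data} with
\[
\sigma_0^+=\sigma_0^-=\lambda\varphi,\qquad\sigma_j^+=0,\quad\sigma_j^-=\sigma_j\quad(j\ge1).
\]
Let $I=[-t/2,(1+t)/2]$. For $\lambda=0$ and the Brownian path, the extended system has a solution over $I$ by Lemma \ref{lem-one-train}, with $U_0^-=0$ and $U_j^-=\sigma_j$ for $j\ge1$. We keep the notation $U_*$ for its extra profile. By Proposition \ref{prop-stab}, the extended system has a solution for all small $(\lambda,\delta)$, which converges to the previous one. By Lemma \ref{lem-smooth} it gives a classical solution of \eqref{rmhd}. By linearity of \eqref{probe}, $z^+=\lambda U_*^{\lambda,\delta}$. Therefore
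\begin{equation}\label{ell-plus}
\ell_N^+=\int_0^1\big\<U_*\big(\tfrac{\zeta+t}2,\tfrac{\zeta-t}2\big),\psi\big\>\,\d\zeta .
\end{equation}

For the other field, \eqref{rmhd-null} and \eqref{data-eddy} give
\[
\frac1\lambda\<(z^--w^-)(v+t,v),\psi\>=\<\varphi,\psi\>+\int_v^{v+t}\<z^-,U_*^{\lambda,\delta}\cdot\nabla\psi\>(u,v)\,\d u .
\]
As $\zeta$ runs over $[0,1]$, $v$ runs over $I_0=[-t/2,(1-t)/2]$, and $\d\zeta=2\,\d v$. We integrate in $v$, exchange the two integrals and insert \eqref{profiles}. The integrals in $v$ then converge uniformly in $u$, as in \eqref{weak}, and we obtain
\begin{equation}\label{ell-minus}
\ell_N^-=\<\varphi,\psi\>+2\int_I\sum_{j\ge1}\bigg(\int_{I_0\cap[u-t,u]}\<\sigma_j,U_*(u,v)\cdot\nabla\psi\>\circ\d B_v^j\bigg)\d u .
\end{equation}

\textit{Step 2: It\^o form.} Fix $u$, and set $f_\tau=U_*(u,u-\tau)$ and $\beta_\tau=B_u-B_{u-\tau}$. The process $f$ is adapted to the Brownian motion $\beta$, because $f_\tau$ is a limit of solutions driven by smooth paths built from $\beta|_{[0,\tau]}$. As in Theorem \ref{thm-limit}(i), we have $\|f_\tau\|_{L^2}=\|\varphi\|_{L^2}$ and, for every smooth field $g$,
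\[
\d\<f,g\>=\sum_j\<f,\sigma_j\cdot\nabla\Pi g\>\circ\d\beta^j .
\]
For adapted integrands, rough integrals against the Stratonovich lift are Stratonovich integrals \cite[Chapter 5]{FH}.

Set $g_j^+=\sigma_j\cdot\nabla\psi$ and $g_j^-=(\nabla\psi)^\top\sigma_j$, so that $\<f,g_j^-\>=\<\sigma_j,f\cdot\nabla\psi\>$. Then
\begin{equation}\label{ito}
\sum_j\<f,g_j^\pm\>\circ\d\beta^j=\<f,S^\pm\psi\>\,\d\tau+\d M^\pm,\qquad S^\pm\psi=\frac12\sum_j\Pi\big(\sigma_j\cdot\nabla\Pi g_j^\pm\big),
\end{equation}
where $\d M^\pm=\sum_j\<f,g_j^\pm\>\,\d\beta^j$. The $\sigma_j$ are orthogonal, with $\|\sigma_j\|_{L^2}^2=4\kappa\|\theta\|_{\ell^\infty}^2\lesssim N^{-2}$. Bessel's inequality gives
\begin{equation}\label{bessel}
\sum_j|\<f,g_j^\pm\>|^2\lesssim N^{-2}\|\nabla\psi\|_{L^\infty}^2\|\varphi\|_{L^2}^2 .
\end{equation}

\textit{Step 3: the two correctors.} The statement is trivial for constant $\psi$, so by linearity we may take $\psi=a_le_l$ with $l\ne0$. We have
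\[
\frac12\sum_j\sigma_j(x)\otimes\sigma_j(y)=2\kappa\sum_k\theta_k^2\,a_k\otimes a_k\,e_k(y-x),
\]
and on the mode $k+l$ the projection $\Pi$ is the matrix $a_{k+l}\otimes a_{k+l}$. It follows that $S^\pm\psi=-\mu^\pm\psi$, where
\begin{align*}
\mu^+&=8\pi^2\kappa\sum_{k\neq-l}\theta_k^2\,(a_k\cdot l)^2(a_l\cdot a_{k+l})^2,\\
\mu^-&=8\pi^2\kappa\sum_{k\ne-l}\theta_k^2\,(a_k\cdot l)(a_k\cdot a_l)(l\cdot a_{k+l})(a_l\cdot a_{k+l}).
\end{align*}
On the support of $\theta$, $a_{k+l}=\pm a_k+O(|l|/N)$. Up to an error $O(1/N)$, both summands are therefore $\theta_k^2$ times $|l|^2\sin^2\vartheta_k\cos^2\vartheta_k$, where $\vartheta_k$ is the angle between $k$ and $l$. The angular mean of $\sin^2\cos^2$ is $1/8$. Comparing the sum with an integral over the annulus, we get
\begin{equation}\label{mu}
\mu^\pm=\mu+O(1/N),\qquad\mu=\pi^2\kappa|l|^2 .
\end{equation}
Note that $-\mu$ is the eigenvalue of $\kappa\Delta/4$ on $\psi$.

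\textit{Step 4: conclusion.} Let $F_\tau=\<f_\tau,\psi\>$. By \eqref{ito}, $\d F=-\mu^+F\,\d\tau+\d M^+$. By \eqref{bessel} and \eqref{mu},
\[
F_\tau=e^{-\mu\tau}\<\varphi,\psi\>+O(\|\varphi\|_{L^2}/N)\quad\text{in }L^2(\P),
\]
uniformly in $u$ and in $\tau\le t$. Together with \eqref{ell-plus}, this proves the estimate for $\ell_N^+$.

Next we insert \eqref{ito} into \eqref{ell-minus}. By \eqref{bessel} and Minkowski's inequality, the martingale part is $O(\|\varphi\|_{L^2}/N)$ in $L^2(\P)$. Up to an error of the same size, and since $2|I_0|=1$, we are left with
\[
\<\varphi,\psi\>\bigg(1-2\mu\int_{I_0}\int_v^{v+t}e^{-\mu(u-v)}\,\d u\,\d v\bigg)=e^{-\mu t}\<\varphi,\psi\> .
\]
This is the estimate for $\ell_N^-$. \qed

\subsection{Proof of Proposition \ref{prop-mhd}}

Normalize the pressure $p$ in \eqref{rmhd} to have zero mean in $x$, so that it is compactly supported in $\zeta$. The fields $\bar y^\pm$, with the pressure $p(t,x_3/L,x)$, solve \eqref{mhd} up to the error $(0,0,L^{-1}\partial_\zeta p)$. This error is supported in a set of length $O(L)$ in $x_3$, so its $H^3$-norm is $O(L^{-1/2})$. The fields $\bar y^\pm$ are bounded in $W^{4,\infty}$, uniformly in $L\ge1$.

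Let $y^\pm$ be the local $H^3$ solution of \eqref{mhd}, and set $\mathcal E^2=\sum_\pm\|y^\pm-\bar y^\pm\|_{H^3}^2$. The terms $L\partial_3$ are skew-symmetric and do not contribute to the energy estimate. The usual commutator bounds then give
\[
\frac{\d\mathcal E}{\d t}\lesssim\mathcal E+\mathcal E^2+L^{-1/2},\qquad\mathcal E(0)=0 .
\]
For $L$ large, $\mathcal E\lesssim L^{-1/2}$ on the part of $[0,T]$ where the solution exists. The solution can therefore be continued up to time $T$, with the same bound. \qed

\begin{thebibliography}{99}

\bibitem{BSS} C. Bardos, C. Sulem, P.-L. Sulem, Longtime dynamics of a conductive fluid in the presence of a strong magnetic field. \emph{Trans. Amer. Math. Soc.} 305 (1988).

\bibitem{BFH} E. Breuillard, P. Friz, M. Huesmann, From random walks to rough paths. \emph{Proc. Amer. Math. Soc.} 137 (2009).

\bibitem{BLS} B. Bringmann, J. L\"uhrmann, G. Staffilani, The wave maps equation and Brownian paths. arXiv:2111.07381.

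\bibitem{BJ} Z. Brze\'zniak, J. Jendrej, Statistical mechanics of the wave maps equation in dimension $1+1$. arXiv:2206.13605.

\bibitem{CaiLei} Y. Cai, Z. Lei, Global well-posedness of the incompressible magnetohydrodynamics. \emph{Arch. Ration. Mech. Anal.} 228 (2018).

\bibitem{CG} K. Chouk, M. Gubinelli, Rough sheets. arXiv:1406.7748.

\bibitem{CGH} C. Cotter, G. Gottwald, D. Holm, Stochastic partial differential fluid equations as a diffusive limit of deterministic Lagrangian multi-time dynamics. \emph{Proc. R. Soc. A} 473 (2017).

\bibitem{DP} A. Debussche, U. Pappalettera, Second order perturbation theory of two-scale systems in fluid dynamics. arXiv:2206.07775.

\bibitem{DH} Y. Deng, Z. Hani, Long time justification of wave turbulence theory. arXiv:2311.10082.

\bibitem{DIP} Y. Deng, A. Ionescu, F. Pusateri, On the wave turbulence theory of 2D gravity waves, II: propagation of randomness. arXiv:2504.14304.

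\bibitem{EM} D. Ebin, J. Marsden, Groups of diffeomorphisms and the motion of an incompressible fluid. \emph{Ann. of Math.} 92 (1970).

\bibitem{FGL} F. Flandoli, L. Galeati, D. Luo, Quantitative convergence rates for scaling limit of SPDEs with transport noise. arXiv:2104.01740.

\bibitem{FlaLuo} F. Flandoli, D. Luo, High mode transport noise improves vorticity blow-up control in 3D Navier--Stokes equations. \emph{Probab. Theory Related Fields} 180 (2021).

\bibitem{FP} F. Flandoli, U. Pappalettera, From additive to transport noise in 2D fluid dynamics. \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 10 (2022).

\bibitem{FH} P. Friz, M. Hairer, \emph{A Course on Rough Paths}, 2nd edition. Springer, 2020.

\bibitem{Gal} L. Galeati, On the convergence of stochastic transport equations to a deterministic parabolic one. \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 8 (2020).

\bibitem{GNNP} S. Galtier, S. Nazarenko, A. Newell, A. Pouquet, A weak turbulence theory for incompressible magnetohydrodynamics. \emph{J. Plasma Phys.} 63 (2000).

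\bibitem{GH} A. Gerasimovi\v{c}s, M. Hairer, H\"ormander's theorem for semilinear SPDEs. \emph{Electron. J. Probab.} 24 (2019).

\bibitem{Gub} M. Gubinelli, Controlling rough paths. \emph{J. Funct. Anal.} 216 (2004).

\bibitem{HXY} L.-B. He, L. Xu, P. Yu, On global dynamics of three dimensional magnetohydrodynamics: nonlinear stability of Alfv\'en waves. \emph{Ann. PDE} 4 (2018).

\bibitem{LG} Y. Lithwick, P. Goldreich, Imbalanced weak magnetohydrodynamic turbulence. \emph{Astrophys. J.} 582 (2003).

\bibitem{Luo} D. Luo, Enhanced dissipation for stochastic Navier--Stokes equations with transport noise. arXiv:2111.12931.

\bibitem{MKG} R. Meyrand, K. Kiyani, S. Galtier, Intermittency in weak magnetohydrodynamic turbulence. arXiv:1409.2092.

\bibitem{SNY} A. Schekochihin, S. Nazarenko, T. Yousef, Weak Alfv\'en-wave turbulence revisited. \emph{Phys. Rev. E} 85 (2012).

\bibitem{Strauss} H. Strauss, Nonlinear, three-dimensional magnetohydrodynamics of noncircular tokamaks. \emph{Phys. Fluids} 19 (1976).

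\end{thebibliography}

\end{document}
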